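\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\PP}{\mathbf P}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\Sieg}{\mathfrak H}
\newcommand{\En}{\mathcal E}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title{The classification of genus-two Lefschetz fibrations with first Betti number two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the genus-two Lefschetz fibrations over the sphere whose total space has first Betti number two, the largest possible value. Each is a fiber sum of copies of one of four holomorphic fibrations: Matsumoto's, or Xiao's of degree $3$, $4$ or $5$. It is determined by its monodromy group and the conjugacy classes of its Dehn twists in that group. In particular, the positive factorizations of types $(6,2)$, $(4,3)$, $(6,7)$ and $(12,19)$ are unique up to Hurwitz moves and conjugation. The decomposition extends to every base and every degree. The proof uses the energy of the harmonic map to an elliptic curve as a Morse function on Torelli space.
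\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Xiao~\cite{Xiao} classified the non-isotrivial holomorphic genus-two fibrations whose fibers map to a fixed elliptic curve. Over $\PP^1$ the degree $d$ of these maps, when they are primitive, is $2$, $3$, $4$ or $5$. The basic examples are four Lefschetz fibrations $f_2,f_3,f_4,f_5$ with $b_1=2$, of types
\[
 (6,2),\qquad (4,3),\qquad (6,7),\qquad (12,19).
\]
Here a fibration has type $(n,s)$ if it has $n$ nonseparating and $s$ separating vanishing cycles. In this paper we drop the complex structure, and show that these four examples account for all smooth genus-two Lefschetz fibrations over the sphere with $b_1=2$.

The monodromy of $f_2$ is Matsumoto's relation~\cite{Mat}. Szab\'o~\cite{Sz} computed the vanishing cycles of $f_3,f_4,f_5$; see also~\cite{Akh,AS}. Huang~\cite{Huang} showed that the factorizations of type $(4,3)$ found by Baykur--Korkmaz~\cite{BK} and by Hamada both describe $f_3$. The last three types lie on the boundary of the region $s\le 2n-5$ allowed for genus-two fibrations over the sphere~\cite{BK,Nak}. Knavel~\cite{Kn} observed that all fibrations on this line have $b_1=2$, and raised the problem of their existence.

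Classification theorems for Lefschetz fibrations are scarce. In genus one, every fibration over the sphere is a fiber sum of copies of the rational elliptic surface~\cite{Moi}. In genus two, Siebert and Tian~\cite{ST} proved that fibrations with irreducible fibers and transitive monodromy are holomorphic, and Auroux~\cite{Aur} obtained a classification up to stabilization. With reducible fibers there are non-holomorphic examples~\cite{OS}. All the fibrations studied here have reducible fibers. Their rigidity is special to genus two: Lee and Serv\'an~\cite{LS} obtained infinitely many inequivalent fibrations on a fixed manifold from the higher-genus versions of Matsumoto's relation.

\subsection{Xiao's fibrations}
Let $\Sigma$ be a closed oriented surface of genus two, and let $E$ be an elliptic curve. A map $\Sigma\to E$ is \emph{primitive} if it is surjective on first homology. The genus-two curves with a primitive holomorphic map of degree $d\ge2$ to $E$ are parametrized by the modular curve $X(d)$ with finitely many points removed. For $d\ge3$ they are the smooth fibers of Xiao's Lefschetz fibration $S(E,d)\to X(d)$. Its type $(n_d,s_d)$ and the genus $g_d$ of its base are~\cite[\S3]{Xiao}
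\begin{equation}\label{eq:xiao}
 n_d=12\Delta_d,\quad s_d=(5d-6)\Delta_d,\quad g_d-1=(d-6)\Delta_d,\qquad
 \Delta_d=\frac{d^2}{24}\prod_{p\mid d}(1-p^{-2}).
\end{equation}
For $d=3,4,5$ this fibration is $f_d$. A branched cover $B\to X(d)$ that is unbranched over the critical values \emph{induces} a holomorphic Lefschetz fibration over $B$ by pullback. For $d=2$ the curves have an extra involution, and induced fibrations are defined in Section~\ref{subsec:family}.

\subsection{The method}
The monodromy of a fibration with $b_1=2$ lies in the stabilizer $G\subset\Mod(\Sigma)$ of the homotopy class of a primitive map $\Sigma\to E$. This group contains the whole Torelli group, so it is much larger than the monodromy group $M$ of Xiao's family.

We compare the two groups using the energy of the harmonic map $\Sigma\to E$, viewed as a function of the complex structure on $\Sigma$. Its minimum set is Xiao's family. Morse theory shows that $G$ is obtained from $M$ by adjoining separating twists, subject only to some commutation relations (Theorem~\ref{thm:presentation}). The argument is an equivariant variant of Mess's proof that the genus-two Torelli group is free~\cite{Mess}.

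This presentation cuts the base of any fibration along circles whose monodromy is a power of a nonseparating twist. Positivity of the singular fibers lets us move the circles until their monodromy is trivial. Each piece then maps to $X(d)$, and the map can be deformed to a branched cover, up to pinching handles.

\subsection{Results}
Throughout, a Lefschetz fibration is relatively minimal and has at least one singular fiber, with one node in each. Fiber sums may use any identification of the fibers.

\begin{theoremA}
Let $f\colon X\to S^2$ be a genus-two Lefschetz fibration of type $(n,s)$.
\begin{enumerate}
\item If $b_1(X)\ge2$, then $f$ is a fiber sum of copies of $f_d$ for a single $d\in\{2,3,4,5\}$.
\item If $(n,s)$ is $(6,2)$, $(4,3)$, $(6,7)$ or $(12,19)$, then $f$ is isomorphic to $f_2$, $f_3$, $f_4$ or $f_5$, respectively.
\item If $s>2n-10$, then $f$ is isomorphic to $f_3$, $f_4$ or $f_5$.
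\end{enumerate}
\end{theoremA}

Thus the three factorizations drawn in~\cite{Sz} are the only ones of their types. The next theorem decides when two fiber sums agree.

\begin{theoremB}
Two genus-two Lefschetz fibrations over $S^2$ with $b_1=2$ are isomorphic if and only if their reference fibers can be identified so that they have the same monodromy group $N$, and their factorizations have the same number of twists in each conjugacy class of $N$.

For each $d\in\{2,3,4,5\}$ and $k\ge2$, the fiber sums of $k$ copies of $f_d$ with $b_1=2$ fall into infinitely many isomorphism classes. Exactly one of them, the untwisted sum, is holomorphic.
\end{theoremB}

Over an arbitrary base all degrees occur, and Xiao's fibrations are again rigid.

\begin{theoremC}
Let $f\colon X\to B$ be a genus-two Lefschetz fibration of type $(n,s)$ over a closed surface of genus $g$, with $b_1(X)\ge 2g+2$. Then, for a single $d\ge2$, $f$ is a fiber sum of surface bundles and of holomorphic fibrations induced by branched covers of $X(d)$. Moreover
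\[
 s\le 2n+5(g-1),
\]
with equality if and only if $d\ge3$ and $f$ is isomorphic to the pullback of $S(E,d)$ by an unbranched cover of $X(d)$.
\end{theoremC}

Sections~\ref{sec:periods} and~\ref{sec:group} compute the group $G$. Section~\ref{sec:cut} cuts the base, and Section~\ref{sec:decomposition} proves Theorems~A and~C. Theorem~B is proved in Sections~\ref{sec:hurwitz} and~\ref{subsec:holomorphic}. These proofs do not use the explicit vanishing cycles. We make no claim about the classification when $b_1\le1$.

\section{Periods and the energy function}\label{sec:periods}

\subsection*{Conventions}
Write $H=H_1(\Sigma;\ZZ)$, with intersection form $x\cdot y$, and $t_c$ for the right-handed Dehn twist about $c$. Loops are composed so that monodromy is a homomorphism. A genus-two Lefschetz fibration is determined by its monodromy, and over any closed base it satisfies~\cite{Mat,En}
\begin{equation}\label{eq:signature}
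 n+2s\equiv0\pmod{10},\qquad \sigma(X)=-\tfrac15(3n+s).
\end{equation}
Over the sphere, isomorphism classes correspond to positive factorizations of $1$ up to Hurwitz moves and global conjugation. We write $\sim$ for equivalence by Hurwitz moves alone, and ${}^{g}W$ for the result of replacing each factor $t$ of $W$ by $gtg^{-1}$.

\subsection{The invariant lattice}
The \emph{degree} of a primitive rank-two sublattice of $H$ with basis $x,y$ is $|x\cdot y|$. Its orthogonal complement has the same degree.

\begin{lemma}\label{lem:lattice}
If $f\colon X\to B$ is a genus-two Lefschetz fibration with $b_1(X)\ge b_1(B)+2$, then its monodromy fixes pointwise a primitive rank-two sublattice $U\subset H$ of degree $d\ge2$.
\end{lemma}

\begin{proof}
The coinvariants of $H$ surject onto the kernel of $H_1(X)\to H_1(B)$. So the invariants have rank at least two, and contain a primitive rank-two sublattice $U$. By Novikov additivity and Meyer's theorem~\cite{Mey}, $\sigma(X)=\sigma_0-s$, where $\sigma_0$ is the signature of the local system $H_\RR$ over the regular values.

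Suppose $d=0$. The symplectic automorphisms fixing $U$ form the additive group of symmetric forms on $H/U$. Nonseparating twists give nonzero semidefinite forms of the same sign. The local monodromies sum to zero, so $n=0$. The local system then extends over $B$ and deforms to the trivial one, so $\sigma_0=0$. Now~\eqref{eq:signature} gives $s=0$, a contradiction. (A more general statement is in~\cite{BHi}.)

If $d=1$, then $H=U\oplus U^\perp$, and $U^\perp$ is the local system of a genus-one Lefschetz fibration with $n$ nodes, or of a torus bundle if $n=0$. Thus $\sigma_0=-2n/3$, and~\eqref{eq:signature} gives $n+12s=0$, again a contradiction.
\end{proof}

From now on fix $U$ of degree $d\ge2$, and put $V=U^\perp$. Every primitive vector $c\in V$ is the first vector of a symplectic basis $\alpha_1,\beta_1,\alpha_2,\beta_2$ of $H$ with
\begin{equation}\label{eq:basis}
 V=\langle\alpha_1,\ d\beta_1-\alpha_2\rangle,\qquad U=\langle\alpha_2,\ d\beta_2-\alpha_1\rangle .
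\end{equation}
Indeed, choose $c'\in V$ and $\beta_1\in H$ with $c\cdot c'=d$ and $c\cdot\beta_1=1$. The class of $d\beta_1-c'$ in $c^\perp/\ZZ c$ is primitive modulo $d$. Changing $\beta_1$ makes it primitive, and we take $\alpha_2$ in this class. In particular all lattices of degree $d$ are equivalent under $\Mod(\Sigma)$.

Let $h\colon H_\RR\to U_\RR$ be the projection along $V_\RR$, so that $h(H)=\frac1dU$. Set
\[
 G=\{\phi\in\Mod(\Sigma):\phi_*|_U=\mathrm{id}\}=\{\phi:h\phi_*=h\}.
\]
A twist $t_c$ lies in $G$ exactly when $[c]\in V$. Let $\Gamma$ be the image of $G$ in $\mathrm{Sp}(H)$. Since $H$ projects onto $\frac1dV$, restriction to $V$ identifies $\Gamma$ with the principal congruence subgroup $\Gamma(d)\subset\mathrm{SL}(V)$.

Put $Z=\Gamma(d)\cap\{\pm1\}$, which is trivial unless $d=2$. The group $\Gamma/Z$ acts freely on the upper half-plane $\HH$. Its cusps are the orbits of pairs $\pm c$ of primitive vectors of $V$. The stabilizer of such a pair is
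\begin{equation}\label{eq:stabilizer}
 \Gamma_c=\langle T_c\rangle\times Z,
\end{equation}
where $T_c$ is the transvection along $c$.

\subsection{Torelli space}
The Siegel space $\Sieg$ consists of the complex structures $J$ on $H_\RR$ that preserve the intersection form and make $|x|^2=x\cdot Jx$ positive definite. A \emph{splitting} $v$ is an unordered orthogonal decomposition $H=H'\oplus H''$ into lattices of rank two. The structures preserving both summands form a submanifold $D_v\cong\HH\times\HH$. Give $\Sieg$ the complete invariant metric that restricts on $D_v$ to the product of the hyperbolic metrics. We use two standard facts.
\begin{enumerate}
\item[(T1)] The $D_v$ are disjoint and locally finite. If $D$ is their union, the period map identifies $\Sieg\setminus D$ with the quotient of Teichm\"uller space by the Torelli group, which acts freely. A positive meridian of $D_v$ is the twist about a separating curve inducing $v$~\cite{Mess}.
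\item[(T2)] Two separating curves inducing the same splitting, or two homologous nonseparating curves, are related by the Torelli group~\cite{Joh}.
\end{enumerate}
For a connected $\Gamma$-invariant set $A\subset\Sieg$, let $\pi_1^\Gamma(A)$ be the fundamental group of its homotopy quotient by $\Gamma$. For $d\ge3$ this is just $\pi_1(\Gamma\backslash A)$. Van Kampen's theorem applies to invariant open covers. An invariant inclusion that is a homotopy equivalence induces an isomorphism on $\pi_1^\Gamma$. By (T1),
\[
 G=\pi_1^\Gamma(\Sieg\setminus D).
\]

\subsection{The energy}
Choose real bases $a_1,b_1$ of $V_\RR$ and $a_2,b_2$ of $U_\RR$ with $a_i\cdot b_i=1$. Let $E$ be the torus $U_\RR/h(H)$ with the complex structure taking $a_2$ to $b_2$. Every elliptic curve arises in this way. Define
\[
 \En(J)=\tfrac d2\bigl(|a_2|^2+|b_2|^2\bigr).
\]
For a Riemann surface this is the energy of the harmonic map to $E$ inducing $h$, when $E$ has area one. We will only use the formula.

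In the complex basis $a_1,a_2$ of $(H_\RR,J)$, the vectors $b_1,b_2$ are the columns of the period matrix
$\Omega=\left(\begin{smallmatrix}\tau&z\\ z&\tau'\end{smallmatrix}\right)$,
and the Hermitian form $|\cdot|^2$ has matrix $(\im\Omega)^{-1}$. Since $|b_2-Ja_2|^2=|a_2|^2+|b_2|^2-2$, we have
\begin{equation}\label{eq:energy-matrix}
 \En=d+\tfrac d2\,\bar u^{T}(\im\Omega)^{-1}u,\qquad u=(z,\ \tau'-i)^T.
\end{equation}
Put $\eta=\tau'-z\im z/\im\tau$. Then $\im\Omega$ is positive exactly when $\tau,\eta\in\HH$. Completing the square gives
\begin{equation}\label{eq:energy-normal}
 \En=d+\tfrac d2|w|^2,\qquad w=\Bigl(\frac{z}{\sqrt{\im\tau}},\ \frac{\eta-i}{\sqrt{\im\eta}}\Bigr),
\end{equation}
and $(\tau,w)$ is a diffeomorphism $\Sieg\to\HH\times\CC^2$.

The group $\mathrm{SL}(V_\RR)$ preserves $\En$ and acts on $\tau$ by M\"obius transformations. It therefore acts cocompactly on each closed sublevel set. Consequently
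\begin{equation}\label{eq:ambient}
 |\nabla\En|\ \text{is bounded away from zero on}\ \{a\le\En\le b\}\ \text{whenever}\ d<a\le b.
\end{equation}

\subsection{The three kinds of splitting}
For a splitting $v$, let $d',d''$ be the degrees of $h$ on $H',H''$, viewed as maps of oriented lattices to $h(H)$. Then $d'+d''=d$. Define the \emph{level} $\ell(v)=|d'|+|d''|$. There are three cases.
\[
\begin{array}{l|c|c}
 \text{kind}&\text{degrees}&\text{level}\\ \hline
 \text{positive}&d'd''>0&d\\
 \text{null}&d'd''=0&d\\
 \text{mixed}&d'd''<0&d+2,\ d+4,\ \dots
\end{array}
\]

\begin{lemma}\label{lem:splittings}
\begin{enumerate}
\item[(a)] On $D_v$ we have $\En\ge\ell(v)$, and the gradient of $\En|_{D_v}$ has length at least $\frac12(\En-\ell(v))$.
\item[(b)] If $v$ is not null, then $\En|_{D_v}$ is proper. Its only critical point is a nondegenerate minimum $J_v$ of value $\ell(v)$. There are finitely many $\Gamma$-orbits of such splittings of each level. Mixed splittings have trivial stabilizer.
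\item[(c)] If $v$ is null, say $d'=0$, then $H'\cap V=\ZZ c$ for a primitive vector $c$; we call $\pm c$ the cusp of $v$. In coordinates with $a_1=c$,
\[
 D_v=\{z=q-p\tau'\},
\]
where $pb_2-qa_2$ is a nonzero vector of the lattice $h(H)$. On $D_v$ we have $\En\ge d+\kappa/\im\tau$, with $\kappa>0$ independent of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $a_2=a'+a''$ and $b_2=b'+b''$ along the splitting. The formula
\[
 h(x)=(x\cdot b_2)\,a_2+(a_2\cdot x)\,b_2
\]
gives $d'=d\,(a'\cdot b')$ and $d''=d\,(a''\cdot b'')$. On $D_v$ we have $\En=\En'+\En''$, where $\En'=\frac d2(|a'|^2+|b'|^2)$ is a function on the first factor $\HH$, and $\En''$ is the analogous function on the second.

If $d'\ne0$, then $\En'=|d'|\cosh r$, where $r$ is the distance to the point at which $b'=\pm Ja'$.

If $d'=0$, then $h|_{H'}$ has rank one, since rank zero would give $V=H'$ and $d=1$. Its kernel is $\ZZ c$. The vectors $a',b'$ are orthogonal to $c$, so $a'=pc$ and $b'=qc$ with $p,q$ real. Thus $\En'=\frac d2(p^2+q^2)|c|^2$, and $|c|^2$ is the reciprocal of the imaginary part in a suitable coordinate on $\HH$.

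In both cases $|\nabla\En'|^2=\En'^2-d'^2\ge(\En'-|d'|)^2$. This proves (a) and the first two assertions of (b).

If $d'd''\ne0$, then $h$ embeds $H'$ and $H''$ as sublattices of $h(H)$ of indices $|d'|$ and $|d''|$. Two splittings with the same degrees and sublattices are related by a symplectic automorphism $\gamma$ with $h\gamma=h$. So there are finitely many orbits of each level. An element of $\Gamma$ that preserves a mixed splitting preserves each summand, because $d'\ne d''$. It is the identity because $h$ is injective on each summand.

For (c), the plane $H''_\RR$ is spanned by $a_2-pa_1$ and $b_2-qa_1$, with complex coordinates $(-p,1)$ and $(z-q,\tau')$. It is a complex line exactly when $z=q-p\tau'$. If $c'\in H'$ and $c\cdot c'=1$, then $pb_2-qa_2=h(c')\ne0$. Hence $p^2+q^2$ has a positive lower bound independent of $v$. Finally $\En''\ge d$ and $|c|^2=((\im\Omega)^{-1})_{11}\ge1/\im\tau$.
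\end{proof}

\subsection{The minimum set}\label{subsec:family}
The minimum set $L=\{w=0\}\cong\HH$ consists of the $J$ for which $h$ is complex linear. So $L\setminus D$ parametrizes the primitive degree-$d$ covers of $E$. By Lemma~\ref{lem:splittings}, $L$ meets $D$ exactly at the points $J_v$ with $v$ positive. The intersections are transverse, since the Hessian of $\En$ vanishes on $L$ and is definite on $D_v$.

The \emph{marked points} of $X(d)$ are its cusps and the images of these $J_v$. Let $Y$ be $X(d)$ with a small open disk removed around each marked point, and put
\[
 M=\pi_1^\Gamma(L\setminus D),\qquad \bar M=M/Z=\pi_1(Y).
\]
The subgroup $Z$ is central and $\bar M$ is free, so $M\cong\bar M\times Z$. In particular,
\begin{equation}\label{eq:lifts}
 \text{conjugate elements of $M$ with the same image in $\bar M$ are equal.}
\end{equation}

The marked points give elements $x_1,\dots,x_m\in M$, defined up to conjugacy. At $J_v$ we take a small positive loop in $L$. It maps to a separating twist in $G$ by (T1). At a cusp $\pm c$ we take the positive loop in the quotient of a horodisk by $\langle T_c\rangle$, and call it a \emph{cusp generator}. It maps to the twist about a nonseparating curve of class $\pm c$. Indeed, in the integral basis~\eqref{eq:basis} the period matrices along $L$ are
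\[
 \begin{pmatrix}\tau&1/d\\ 1/d&\tau_0\end{pmatrix}
\]
with $\tau_0$ fixed. As $\im\tau\to\infty$, the curve tends to $\CC/(\ZZ+\ZZ\tau_0)$ with the distinct points $0$ and $1/d$ identified, and $e^{2\pi i\tau}$ is a smoothing parameter for the node~\cite[Chapter~III]{Fay}.

For $d\ge3$ the map $M\to G$ is the monodromy of $S(E,d)$. For any $d\ge2$, let $\varphi\colon B\to X(d)$ be a branched cover that is unbranched over the marked points. Suppose that $\rho$ lifts $\varphi_*\colon\pi_1(\varphi^{-1}Y)\to\bar M$ to $M$, with local monodromies conjugate to the $x_i$. Lifting $\varphi$ gives a $\rho$-equivariant holomorphic map to Teichm\"uller space. The resulting family of curves is completed by the nodal fibers above to a holomorphic Lefschetz fibration with monodromy $\rho$. We say that it is \emph{induced} by $\varphi$.

Some $x_i$ is separating. For $d\ge3$ this follows from~\eqref{eq:xiao}. For $d=2$ there are three cusps and one orbit of positive splittings, of degrees $(1,1)$. We number the elements so that $x_m$ is separating.

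For $d\le5$ the curve $X(d)$ is a sphere, and we choose the $x_i$ to project to standard generators of $\bar M$, with product $1$. Put
\[
 W_d=x_1\cdots x_m\quad(d=3,4,5),\qquad W_2=(x_1x_2x_3x_4)^2 .
\]
For $d=2$ the element $\theta=x_1x_2x_3x_4\in Z$ is nontrivial, because the type $(3,1)$ violates~\eqref{eq:signature}. In all four cases, therefore, the factors of $W_d$ generate $M$. We take $f_d$ to be the fibration with factorization $W_d$. Theorem~A(2) will confirm that $f_2$ is Matsumoto's fibration.

\section{A presentation of the stabilizer}\label{sec:group}

Let $\mathcal V$ be a set of representatives for the $\Gamma$-orbits of null and mixed splittings. For null $v$, let $x_{j(v)}$ be the cusp generator at the cusp of $v$.

\begin{theorem}\label{thm:presentation}
There are twists $y_v$, $v\in\mathcal V$, about separating curves whose splittings lie in the orbits of the $v$, such that
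\[
 G=\bigl\langle\, M,\ y_v\ (v\in\mathcal V)\ \bigm|\ [y_v,x_{j(v)}]=1\ \text{for null }v\,\bigr\rangle .
\]
\end{theorem}

So $G$ is a multiple HNN extension of $M$ with trivial or infinite cyclic edge groups. In particular $M\to G$ is injective, and the monodromy groups of $f_3,f_4,f_5$ are free of ranks $6,12,30$. We prove the theorem by computing $\pi_1^\Gamma$ of the sets
\[
 C_a=\{\En<a\}\setminus D .
\]

\subsection{The lowest level}\label{subsec:lowest}
For a primitive $c\in V$, write $\tau_c$ for the coordinate $\tau$ in a basis with $a_1=c$. Choose $T$ so large that the horodisks $\{\im\tau_c>T\}\subset L$ have disjoint closures, which miss the points $J_v$. Choose an invariant family of small disjoint disks $O_v\subset L$ around the points $J_v\in L$, missing the horodisks.

By~\eqref{eq:energy-normal}, the set $\{\En<d+\epsilon\}$ is the product of $L$ with a four-ball. For small $\epsilon>0$, Lemma~\ref{lem:splittings} describes its intersection with $D$.
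\begin{itemize}
\item It misses $D_v$ if $v$ is mixed.
\item It meets a null $D_v$ with cusp $\pm c$ only where $\im\tau_c>2T$.
\item It meets a positive $D_v$ in the graph of a map from the four-ball to a small neighborhood of $J_v$ in $O_v$.
\end{itemize}
The last statement follows from transversality and properness for one splitting in each of the finitely many orbits. For the other splittings we use the translated product coordinates.

Cover $C_{d+\epsilon}$ by the open subsets $A_c$ where $\im\tau_c>T$, and the open subset $A_0$ where $\im\tau_c<2T$ for all $c$. Straightening the graphs shows that $A_0\cap L\subset A_0$ is a homotopy equivalence. Thus $\pi_1^\Gamma(A_0)=M$. The overlap $A_0\cap A_c$ is contractible, with stabilizer $\Gamma_c$. By~\eqref{eq:stabilizer} it contributes the group $\langle x_j\rangle\times Z$, where $x_j$ is the cusp generator.

It remains to describe $A_c$. Use coordinates with $a_1=c$, and define real functions $p,q$ by $z=q-p\tau'$. By Lemma~\ref{lem:splittings}(c), each removed divisor is given by fixing $(p,q)$. The removed values form a closed discrete set $\Lambda_c\subset\RR^2$ that does not contain $0$.

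Fix $\re\tau$, $z$ and $\tau'$, and let $\im\tau$ increase to infinity. By~\eqref{eq:energy-matrix}, $\En$ is nonincreasing, with limit $d+\frac d2|\tau'-i|^2/\im\tau'$. So the allowed values of $\im\tau$ form a half-line if $\tau'$ lies in a certain open disk, and there are none otherwise. It follows that
\[
 (\re\tau,p,q)\colon A_c\longrightarrow\RR\times(\RR^2\setminus\Lambda_c)
\]
is a homotopy equivalence. It is equivariant, with $T_c$ translating the first factor and $Z$ acting by $\pm1$ on the second. The quotient of $\RR^2\setminus\Lambda_c$ by $Z$ is a punctured plane, with a cone point at $0$ if $d=2$. Hence
\[
 \pi_1^{\Gamma_c}(A_c)=\langle x_j\rangle\times(Z*F_j).
\]
Here $F_j$ is free on positive meridians $y_v$, one for each null $v\in\mathcal V$ with $j(v)=j$.

By van Kampen's theorem, $\pi_1^\Gamma(C_{d+\epsilon})$ is obtained by amalgamating these groups with $M$ along $\langle x_j\rangle\times Z$. This adjoins the generators $y_v$ for null $v$, with exactly the relations $[y_v,x_{j(v)}]=1$.

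\subsection{Between the levels}
The function $\En$ is not proper modulo $\Gamma$, so we use uniform gradient bounds.

\begin{lemma}\label{lem:flow}
Let $\psi$ be a smooth function on $\Sieg$, and let $a<b$. Suppose that for each $b'<b$ the gradients of $\psi$ and of all the $\psi|_{D_v}$ are uniformly bounded away from zero on $\{a\le\psi\le b'\}$. Then the inclusion $\{\psi<a\}\setminus D\subset\{\psi<b\}\setminus D$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Fix $b'$. Since $D$ is a closed submanifold, a partition of unity gives a bounded vector field tangent to $D$, along which $\psi$ is nonincreasing everywhere and decreases at rate at least one on $\{a\le\psi\le b'\}$. The metric is complete, so the flow exists for all time. It preserves the complement of $D$ and pushes $\{\psi\le b'\}$ into $\{\psi<a\}$. As $b'$ is arbitrary, all relative homotopy groups vanish.
\end{proof}

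By~\eqref{eq:ambient} and Lemma~\ref{lem:splittings}(a), the inclusion $C_{d+\epsilon}\subset C_{d+2}$ is a homotopy equivalence.

\subsection{The higher levels}
Let $\ell\in\{d+2,d+4,\dots\}$. The points $J_v$ of level $\ell$ form finitely many free orbits. At each of them $d\En\ne0$, and $\En|_{D_v}$ has a nondegenerate minimum. By the Morse lemma on $D_v$, there are coordinates $(\xi,t,u)\in\RR^4\times\RR\times\RR$ centered at $J_v$ with
\[
 \En=\ell+u,\qquad D_v=\{t=0,\ u=|\xi|^2\}.
\]
Choose equivariantly small boxes $K_v=\{|\xi|,|t|,|u|<r\}$, with $r<1$, whose closures are disjoint and meet no other component of $D$. Let $\chi\colon\RR\to[0,1]$ be a smooth function supported in $(-r,r)$ and equal to $1$ near $0$. For small $\delta>0$, put
\[
 \psi=\En-\delta\,\chi(|\xi|)\chi(t)\chi(u)
\]
on each box, and $\psi=\En$ elsewhere. Then $\{\psi<\ell+2\}=\{\En<\ell+2\}$.

We claim that Lemma~\ref{lem:flow} applies to $\psi$ with $a=\ell$ and $b=\ell+2$. The ambient gradient is controlled by~\eqref{eq:ambient} when $\delta$ is small. On components of $D$ of other levels we have $\psi=\En$, and Lemma~\ref{lem:splittings}(a) applies. On a component $D_v$ of level $\ell$, the function $\psi$ equals $\En-\delta$ near $J_v$ and equals $\En$ outside a compact set. For small $\delta$ it is proper, and its only critical point is $J_v$, of value $\ell-\delta$. There are finitely many orbits of these components, so the claim follows. Thus $C_{\ell+2}$ is homotopy equivalent to its subset $\{\psi<\ell\}\setminus D$.

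This subset is the union of $C_\ell$ and the open sets
\[
 K_v'=\{(\xi,t,u)\in K_v:u<\delta\chi(|\xi|)\chi(t)\}\setminus D_v .
\]
Each $K'_v$ meets $C_\ell$ in the contractible half-box $\{u<0\}$. The parts of $K_v'$ where $t>0$ and where $t<0$ are contractible. The slice $t=0$ has two contractible components, one on each side of $D_v$. Hence $\pi_1(K'_v)$ is infinite cyclic, generated by a meridian.

Van Kampen's theorem now shows that $\pi_1^\Gamma(C_{\ell+2})$ is the free product of $\pi_1^\Gamma(C_\ell)$ with one infinite cyclic group $\langle y_v\rangle$ for each orbit of level $\ell$. Passing to the direct limit proves Theorem~\ref{thm:presentation}.\qed

\section{Cutting the base}\label{sec:cut}

In this section $f\colon X\to B$ is a Lefschetz fibration with monodromy $\rho$ in $G$. Let $B^\circ$ be the complement of small open disks around the critical values, and call its boundary circles \emph{critical}. We orient each boundary circle of a subsurface as the boundary of a disk capping it off. The monodromy of a critical circle is then a right-handed twist.

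\subsection{The vanishing cycles}
Theorem~\ref{thm:presentation} gives a homomorphism
\begin{equation}\label{eq:lambda}
 \lambda\colon G\to\ZZ,\qquad \lambda(M)=0,\quad \lambda(y_v)=1 .
\end{equation}

\begin{lemma}\label{lem:cycles}
The monodromy of each critical circle is conjugate in $G$ to one of $x_1,\dots,x_m$.
\end{lemma}

\begin{proof}
By (T2), every right-handed twist in $G$ is conjugate in $G$ to some $x_i$ or some $y_v$. The values of $\lambda$ on the critical circles sum to zero, so the second case does not occur.
\end{proof}

\subsection{Two kinds of subsurface}
A compact connected subsurface $R\subset B^\circ$ is \emph{modular} if, after conjugating $\rho|_{\pi_1R}$ in $G$, the following hold:
\begin{itemize}
\item its image lies in $M$;
\item each critical circle of $R$ has monodromy conjugate in $M$ to some $x_i$;
\item each other boundary circle has monodromy conjugate in $M$ to $x_j^k$, for a cusp generator $x_j$ and some $k\in\ZZ$.
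\end{itemize}
We call $k$ the \emph{weight} of the circle. Critical circles have weight one. Recall that a nonzero power of a Dehn twist determines both the curve and the exponent.

A compact connected subsurface $Q\subset B^\circ$ is \emph{cuspidal} if its monodromy preserves the isotopy class of a nonseparating curve $c$ with $[c]\in V$, and each boundary monodromy is a power of $t_c$. Parallel transport then defines $c$ in every fiber over $Q$. By~\eqref{eq:stabilizer}, the stabilizer of $c$ in $G$ has a homomorphism to $\ZZ$ taking $t_c$ to $1$. Therefore
\begin{equation}\label{eq:sum}
 \text{the exponents of $t_c$ on the boundary circles of $Q$ sum to zero.}
\end{equation}

\subsection{Circles with trivial monodromy}

\begin{proposition}\label{prop:cut}
There are disjoint compact connected subsurfaces $B_1,\dots,B_r\subset B$, containing all the critical values, such that each $B_i\cap B^\circ$ is modular and each $\partial B_i$ is a single circle with trivial monodromy.
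\end{proposition}

\begin{proof}
Consider decompositions $B^\circ=R\cup Q$ into compact subsurfaces meeting along interior circles, such that the components of $R$ are modular and those of $Q$ are cuspidal.

\smallskip\noindent\emph{Step 1: such a decomposition exists.}
Start with a complex $K_M$ with fundamental group $M$. Attach an interval at the base point for each mixed $v\in\mathcal V$. For each null $v\in\mathcal V$, attach a cylinder with both ends along a loop representing $x_{j(v)}$. By Theorem~\ref{thm:presentation} the resulting complex $K$ has fundamental group $G$.

Choose a map $B^\circ\to K$ inducing $\rho$. By Lemma~\ref{lem:cycles} we can make each critical circle map to a loop $x_i$ in $K_M$. Make the map transverse to the midpoints of the intervals and the middle circles of the cylinders. Their preimage is a finite union of interior circles. Let $Q$ be a thin neighborhood of it, and let $R$ be the closure of the complement. Each annulus of $Q$ is cuspidal. The map on $R$ deforms into $K_M$, so its components are modular.

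\smallskip\noindent\emph{Step 2: negative weights can be removed.}
Choose a decomposition for which $R$ has as few boundary circles as possible. Suppose that a component $R_0$ has a boundary circle $\gamma$ with monodromy conjugate to $x_j^k$, where $k<0$.

Choose a map $\varphi\colon R_0\to Y$ inducing $\pi_1R_0\to\bar M$. We can make it collapse each boundary circle of weight zero to an interior point. We can also make it map each other boundary circle to the corresponding circle $\partial_iY$ by a covering whose degree is the weight. Take an embedded arc $\alpha\subset Y$ from $\partial_jY$ to the separating circle $\partial_mY$, missing the images of the collapsed circles. Make $\varphi$ transverse to $\alpha$, and orient $\varphi^{-1}(\alpha)$ by pulling back the coorientation.

An arc of $\varphi^{-1}(\alpha)$ can start only on a circle of positive weight over $\partial_jY$, or on a circle of negative weight over $\partial_mY$. There are no circles of the second kind, since only critical circles lie over $\partial_mY$. Some arc $\beta$ ends on $\gamma$. It therefore starts on a circle $\gamma'$ of weight $k'>0$ over $\partial_jY$.

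Let $P\subset R_0$ be a regular neighborhood of $\gamma\cup\beta\cup\gamma'$, a pair of pants. The path $\varphi(\beta)$ is a loop inside $\alpha$, so it is null-homotopic. After a single conjugation in $M$, the two generators of $\pi_1P$ thus have the same images in $\bar M$ as $x_j^k$ and $x_j^{k'}$. By~\eqref{eq:lifts} their monodromies equal $x_j^k$ and $x_j^{k'}$. So $P$ is cuspidal.

Move $P$ from $R$ to $Q$. What remains of $R_0$ is modular, with a new boundary circle of weight $k+k'$. The enlarged component of $Q$ is cuspidal: the circles along which $P$ is attached have nonzero weight, so the distinguished curves on their two sides agree. This also covers the case in which $\gamma$ and $\gamma'$ bound the same component of $Q$. The number of boundary circles of $R$ has dropped, a contradiction. Hence all weights are nonnegative.

\smallskip\noindent\emph{Step 3: positive weights can be removed.}
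Let $Q_0$ be a component of $Q$, with curve $c$. Let $\gamma_i$ be its noncritical boundary circles, with weights $k_i\ge0$ as boundary circles of $R$. As boundary circles of $Q_0$ they have monodromy $t_c^{-k_i}$. Each critical circle of $Q_0$ has monodromy $t_c$. By~\eqref{eq:sum}, there are exactly $\sum k_i$ of them.

Join each critical circle of $Q_0$ to one of the $\gamma_i$, using disjoint arcs in $Q_0$ with $k_i$ of them ending on $\gamma_i$. Add to $R$ a regular neighborhood of $\gamma_i$ together with its arcs and critical circles. The new boundary circle has trivial monodromy. If $k_i>0$, then $t_c^{k_i}$ is conjugate in $M$ to $x_j^{k_i}$, so $t_c$ is conjugate in $M$ to $x_j$. The enlarged component is therefore still modular.

After doing this for every $Q_0$, all critical circles lie in $R$, and all other boundary circles of $R$ have trivial monodromy. In each component of $R$, cut along arcs to join the noncritical boundary circles into one, or remove a small disk if there are none. Filling in the critical disks, and discarding components without critical values, gives the $B_i$.
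\end{proof}

\section{The decomposition into holomorphic fibrations}\label{sec:decomposition}

\subsection{Branched covers}
A \emph{pinch} collapses to points some disjoint interior subsurfaces, each with one boundary circle. We need the following case of a theorem of Edmonds~\cite{Ed}, and recall a proof; compare~\cite{Ry}.

\begin{lemma}\label{lem:edmonds}
Let $F$ be a compact connected oriented surface with nonempty boundary. Suppose that $\varphi\colon F\to Y$ maps each boundary circle of $F$ to a boundary circle of $Y$ by an orientation-preserving homeomorphism. Then $\varphi$ is homotopic, relative to the boundary, to a pinch followed by a branched cover.
\end{lemma}

\begin{proof}
Choose disjoint arcs cutting $Y$ into a disk $O$. Make $\varphi$ transverse to them, with as few closed components in the preimage as possible. By the orientation argument of Step~2 above, each arc in the preimage joins points over opposite ends of an arc of $Y$. We may assume that it maps homeomorphically.

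Cut $F$ along the preimage. Each piece maps to $O$. Each of its boundary circles is either a closed component of the preimage or a positive covering of $\partial O$. If there are closed components, then by connectedness some piece has boundary circles of both kinds. In that piece, join a closed component to an arc lying over the same side of $O$. A homotopy near this path bands the two together, contradicting minimality.

So the boundary circles of each piece cover $\partial O$ with positive degrees. Pinch the handles of the piece. A rational function with poles of these orders, restricted to the preimage of a large disk, extends the boundary map to a branched cover of $O$. Since $O$ is contractible, the new map is homotopic to the old one relative to the boundary of the piece.
\end{proof}

\subsection{An arbitrary base}
We prove Theorem~C. By Lemma~\ref{lem:lattice} the monodromy lies in $G$ for some $d\ge2$. Proposition~\ref{prop:cut} writes $f$ as the fiber sum of a surface bundle and of fibrations over the capped-off surfaces $B_i$. The monodromy of each of the latter lies in $M$, and its projection to $\bar M$ is induced by a map as in Lemma~\ref{lem:edmonds}.

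A pinched subsurface has monodromy in the abelian group $Z$. Its boundary therefore has trivial monodromy, and it splits off as a surface bundle. What remains is induced by a branched cover of $X(d)$. This proves the first assertion.

Consider an induced summand of type $(n',s')$, whose base has genus $g'$ and degree $k$ over $X(d)$. For $d\ge3$, equation~\eqref{eq:xiao} gives $s_d=2n_d+5(g_d-1)$. By the Riemann--Hurwitz formula,
\[
 s'=2n'+5k(g_d-1)\le 2n'+5(g'-1),
\]
with equality exactly when the cover is unbranched. For $d=2$ the type is $(3k,k)$, and $k$ is even by~\eqref{eq:signature}, so $s'<2n'+5(g'-1)$.

Suppose that there are $r\ge1$ induced summands, and that the bases of the bundles have total genus $g''$. Adding the inequalities gives $s\le 2n+5(g-g''-r)$. Equality in Theorem~C therefore holds exactly when $d\ge3$, $r=1$, $g''=0$ and the cover is unbranched. Since genus-two bundles over the sphere are trivial, the theorem follows.\qed

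\subsection{The sphere}

\begin{proposition}\label{prop:sphere}
Let $W$ be a nonempty positive factorization of $1$ with all its factors in $G$. Then $d\le5$, and there are $g_1,\dots,g_k\in G$ with
\begin{equation}\label{eq:normal}
 W\sim{}^{g_1}W_d\cdots{}^{g_k}W_d .
\end{equation}
\end{proposition}

\begin{proof}
The surfaces $B_i$ of Proposition~\ref{prop:cut} are disks. Choosing vanishing paths adapted to them, we see that $W$ is Hurwitz equivalent to a product of blocks ${}^{g}W'$. In each block $g\in G$, and $W'$ is a factorization of $1$ into conjugates in $M$ of the $x_i$.

By Lemma~\ref{lem:edmonds}, the image of $W'$ in $\bar M$ is induced by a branched cover $S^2\to X(d)$, say of degree $e$. Hence $X(d)$ is a sphere and $d\le5$. By the same lemma, the image of $(x_1\cdots x_m)^e$ is also induced by a branched cover of degree $e$. We may take both covers to be rational maps.

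The rational maps of degree $e$ that are unbranched over the marked points form a Zariski open subset of $\PP^{2e+1}$, which is connected. Along a path of such maps, the preimages of the marked points move by an isotopy. So the two factorizations in $\bar M$ agree up to Hurwitz moves and conjugation. Distinct $x_i$ have nonconjugate images in $\bar M$, so by~\eqref{eq:lifts} the same holds in $M$. Thus $W'$ is Hurwitz equivalent to a conjugate of $(x_1\cdots x_m)^e$. For $d=2$ its product is $\theta^e$, so $e$ is even.
\end{proof}

Together with Lemma~\ref{lem:lattice}, this proves Theorem~A(1).

\subsection{The four types}
We use an observation of Baykur and Korkmaz~\cite{BK}. Choose one component from each reducible fiber. These are $s$ orthogonal classes of square $-1$. Their orthogonal complement contains the fiber class, which is rationally nonzero and has square zero. Hence $b_2^+\ge1$ and $b_2^-\ge s+1$.

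Substituting $e(X)=n+s-4$ and~\eqref{eq:signature} into $e-\sigma=2-2b_1+2b_2^-$ gives
\[
 2n-s\ge10-\tfrac52\,b_1(X).
\]
Also $2n-s$ is divisible by $5$. So $s>2n-10$ forces $b_1(X)\ge2$, as in~\cite{Kn}. A sum of $k$ copies of $f_d$ has $2n-s=5k$ for $d=3,4,5$, and $2n-s=10k$ for $d=2$. Part~(1) now gives part~(3), and with it the last three cases of part~(2).

For type $(6,2)$ we have $0=e+\sigma=2-2b_1+2b_2^+$. Again $b_1\ge2$, and part~(1) applies. This completes the proof of Theorem~A.\qed

\section{The Hurwitz classification}\label{sec:hurwitz}

Now let $d\le5$. The elements $g_i$ in~\eqref{eq:normal} are not unique. We show that a shortest choice is determined by the invariants in Theorem~B.

\subsection{Changing the summands}
The monodromy group $N$ of~\eqref{eq:normal} is generated by the groups $g_iMg_i^{-1}$. We recall some standard moves; see~\cite{Aur2}.

Let $F$ be a block of factors with product $1$. It can be moved past any other factor unchanged, and it can be permuted cyclically. If $t$ is a factor outside $F$, then $tF\sim({}^{t}F)\,t\sim t\,({}^{t}F)$. If $t$ is a factor of $F$, write $F\sim tF'$; then $tF'\sim{}^{t}(F't)\sim{}^{t}F$. Consequently the Hurwitz class of~\eqref{eq:normal} does not change if we permute the $g_i$, or if we replace $g_i$ by $rg_i$ with $r\in g_jMg_j^{-1}$ for some $j$.

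\subsection{Counting letters}
Let $\mathcal X=\{x_1,\dots,x_{m-1}\}$, with $\theta$ adjoined if $d=2$. This set generates $M$ and contains all the cusp generators. Put $\mathcal S=\mathcal X\cup\{y_v\}$. By Theorem~\ref{thm:presentation}, $G$ has a presentation on $\mathcal S$ whose only relations are commutations between generators, together with $\theta^2=1$ if $d=2$. Thus $G$ is a graph product of cyclic groups, and for $d=3,4,5$ it is a right-angled Artin group.

In such a group distinct generators are not conjugate, and the centralizer of a generator is generated by the generators that commute with it~\cite{Bar}. The argument below is a form of the ping-pong argument of Genevois for graph products~\cite{Gen,GM}.

Let $\mathcal R$ be the set of conjugates of elements of $\mathcal S$. For $r\in\mathcal R$ define a function $\nu_r$ on $G$ by $\nu_r(1)=0$ and
\[
 \nu_r(gx^{\pm1})=
 \begin{cases}\nu_r(g)\pm1&\text{if }gxg^{-1}=r,\\ \nu_r(g)&\text{otherwise,}\end{cases}
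 \qquad x\in\mathcal S .
\]
It takes values in $\ZZ$, or in $\ZZ/2$ if $r$ has order two. The form of the relations shows that it is well defined, and it satisfies $\nu_r(gg')=\nu_r(g)+\nu_{g^{-1}rg}(g')$. Length will mean word length in $\mathcal S$.

\begin{lemma}\label{lem:nu}
Let $r,r'\in\mathcal R$.
\begin{enumerate}
\item[(a)] If $\nu_r(g)\ne0$, then one of $r^{\pm1}g$ is shorter than $g$.
\item[(b)] If $r'$ commutes with $r$, then $\nu_r(r'g)-\nu_r(g)$ is $1$ for $r'=r$ and $0$ otherwise.
\item[(c)] If $r'$ does not commute with $r$, then $\nu_r(a)$ is the same for all $a$ with $a^{-1}r'a\in\mathcal S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), delete from a shortest word for $g$ a letter that changes $\nu_r$. In (b) the difference is independent of $g$. Write $r'=axa^{-1}$ and evaluate it at $g=a$.

For (c), two choices of $a$ conjugate the same generator $x$ to $r'$. They differ on the right by a word in the generators commuting with $x$. Each letter of this word changes only a function $\nu_{r''}$ with $r''$ commuting with $r'$.
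\end{proof}

\subsection{Shortest representatives}

\begin{proposition}\label{prop:shortest}
Choose $g_1,\dots,g_k$ in~\eqref{eq:normal} with the least total length. Then $g_i$ is the unique shortest element of the coset $Ng_i$.
\end{proposition}

\begin{proof}
The set $\mathcal R_0=\{g_jxg_j^{-1}:1\le j\le k,\ x\in\mathcal X\}$ generates $N$. Let
\[
 \mathcal F=\{g\in G:\nu_r(g)=0\text{ for all }r\in\mathcal R_0\}.
\]
By Lemma~\ref{lem:nu}(a) and minimality, each $g_i$ lies in $\mathcal F$. So does every shortest element of a coset $Ng$. It suffices to show that $\mathcal F$ meets each coset at most once.

We first claim that, if $r,r'\in\mathcal R_0$ do not commute, then $\nu_r(g)$ and $\nu_{r'}(g)$ are never both nonzero. Otherwise take a shortest such $g$, and write $g=ax^{\pm1}$ with $a$ shorter. The last letter changes exactly one of the two functions, say $\nu_{r'}$. Then $r'=axa^{-1}$ and $\nu_r(a)\ne0$. But $g_j^{-1}r'g_j\in\mathcal S$ for some $j$, so Lemma~\ref{lem:nu}(c) gives $\nu_r(a)=\nu_r(g_j)=0$. This proves the claim.

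Now let $g\in\mathcal F$ and $1\ne u\in N$. Write $u=r_1^{e_1}\cdots r_l^{e_l}$, with $r_i\in\mathcal R_0$ and $l$ minimal. We show by induction on $l$ that $\nu_{r_1}(ug)\ne0$. Let $j$ be the first index for which $r_j$ does not commute with $r_1$, or $j=l+1$ if there is none. By minimality, $r_2,\dots,r_{j-1}$ are different from $r_1$.

Put $g'=r_j^{e_j}\cdots r_l^{e_l}g$. If $j\le l$, then $\nu_{r_j}(g')\ne0$ by induction, and the claim gives $\nu_{r_1}(g')=0$. If $j=l+1$, then $g'=g$, and again $\nu_{r_1}(g')=0$. Lemma~\ref{lem:nu}(b) now gives $\nu_{r_1}(ug)=e_1\ne0$. Hence $ug\notin\mathcal F$.
\end{proof}

\subsection{The complete invariant}\label{subsec:complete}
Hurwitz moves preserve $N$ and the number of factors in each of its conjugacy classes. Conversely, suppose that two factorizations with $b_1=2$ share these data. The group $N$ determines $U$, so both lie in the same group $G$. Put both in the form~\eqref{eq:normal}, with least total length.

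The edge stabilizers of the Bass--Serre tree of Theorem~\ref{thm:presentation} consist of powers of nonseparating twists. So the separating twist $x_m$ fixes only one vertex, and therefore
\begin{equation}\label{eq:vertex}
 gx_mg^{-1}\in M\quad\Longrightarrow\quad g\in M .
\end{equation}
The factors of~\eqref{eq:normal} that are conjugate in $G$ to $x_m$ are the $g_ix_mg_i^{-1}$, each occurring once in its block, or twice if $d=2$. If $gx_mg^{-1}$ is conjugate in $N$ to $g_ix_mg_i^{-1}$, then~\eqref{eq:vertex} gives $g\in Ng_iM=Ng_i$. So the data determine the cosets $Ng_i$ with their multiplicities. By Proposition~\ref{prop:shortest} they determine the $g_i$ up to order. This proves the first assertion of Theorem~B.

\subsection{Infinitely many sums}
The homomorphism $\lambda$ of~\eqref{eq:lambda} vanishes on $N$. So the multiset $\{\lambda(g_i)\}$ is a Hurwitz invariant of~\eqref{eq:normal}.

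Suppose that a global conjugation by $\phi\in\Mod(\Sigma)$ carries~\eqref{eq:normal} to another factorization in $G$. Then $\phi$ preserves $V$, so it normalizes $G$ and preserves the three kinds of splitting. Since $G$ is generated by twists, $\phi$ also preserves $\lambda$. By Proposition~\ref{prop:sphere}, ${}^{\phi}W_d\sim{}^{g}W_d$ for some $g\in G$. Conjugation therefore replaces $g_i$ by $\phi g_i\phi^{-1}g$, and translates the multiset by $\lambda(g)$.

Hence $\max\lambda(g_i)-\min\lambda(g_i)$ is an isomorphism invariant. The basis~\eqref{eq:basis} exhibits a null splitting, so there is a generator $y=y_v$. For $k\ge2$, the choices
\[
 (g_1,\dots,g_k)=(1,\dots,1,y^j),\qquad j=0,1,2,\dots,
\]
give pairwise non-isomorphic fibrations with $b_1=2$.

\section{The total spaces}\label{sec:total}

\subsection{Other elliptic curves}
The choice of $E$ was arbitrary. If $W_d'$ is the factorization obtained from another choice, then Proposition~\ref{prop:sphere} gives $W_d'\sim{}^{g}W_d$ for some $g\in G$. So $f_d$ does not depend on $E$, and neither does the conjugacy class of $M$ in $G$.

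\subsection{Holomorphic sums}\label{subsec:holomorphic}
By the proof of Proposition~\ref{prop:sphere}, the untwisted sum $(W_d)^k$ is induced by a rational map. It is therefore holomorphic.

Conversely, suppose that~\eqref{eq:normal} describes a holomorphic fibration. Its total space has $b_1=2$, so it is K\"ahler and its Albanese variety is an elliptic curve. The Albanese map is holomorphic on each smooth fiber, and its kernel on $H_\RR$ is $V_\RR$. Thus the periods of the fibers lie in the minimum set $L$ for a suitable $E$. It follows that $N\subset gMg^{-1}$ for some $g\in G$. By~\eqref{eq:vertex}, every $g_i$ lies in $gM$. The factorization is then Hurwitz equivalent to ${}^{g}(W_d)^k$. This completes the proof of Theorem~B.\qed

\subsection{Fundamental groups and sections}
Each $f_d$ has a smooth section, and its total space has fundamental group $\ZZ^2$; see~\cite{Sz} and~\cite[Appendix~B]{BHa}, and~\cite{Mat,OS} for $d=2$. So the quotient of $\pi_1(\Sigma)$ by the vanishing cycles of $f_d$ is $\ZZ^2$. Sections of the summands can be joined in any fiber sum. By Theorem~A, every genus-two Lefschetz fibration $X\to S^2$ with $b_1(X)=2$ therefore has a smooth section. Its fundamental group is a quotient of $\ZZ^2$ of rank two, so $\pi_1(X)\cong\ZZ^2$.

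\end{document}
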